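# Convex Hamiltonian systems on tori with few rotation vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex, time-periodic Hamiltonian system with one degree of freedom has an orbit with every rotation number. It is an old question whether systems with more degrees of freedom have an orbit, minimizing or not, with every rotation vector. We show that the answer is negative from two degrees of freedom on, even if "every" is weakened to "almost every". The rotation vectors of all orbits can occupy an arbitrarily small part of any given bounded set, and a set of positive measure can be missed by systems arbitrarily $C^\infty$-close to an integrable one. We also construct smooth reversible Finsler metrics on the three-torus for which the asymptotic directions of all geodesics form a set of arbitrarily small measure.

## 1. Introduction

This paper is about what is left of the invariant tori of a convex integrable system once they are destroyed. We ask for the weakest kind of remnant: a single orbit with the same rotation vector.

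In the lowest dimension such orbits always exist. Aubry and Le Daeron [2] and Mather [15] proved this for twist maps of the annulus, and Denzler [10] for time-periodic convex Hamiltonians on the circle. Likewise, a Riemannian or reversible Finsler two-torus has a geodesic in every direction [12, 19, 4]. All these orbits are found by minimizing the action.

In higher dimensions minimization does not suffice. Hedlund [12] found a metric on the three-torus whose minimal geodesics have very few directions; see also [5, 8]. Mather [16] showed that every vector is the rotation vector of a minimizing invariant measure. Such a measure need not be ergodic, so it need not carry an orbit with that rotation vector.

These negative results concern minimizers only, and there were reasons to expect that other orbits fill the gaps. Rational vectors are realized by periodic orbits, which Bernstein and Katok [7] studied near integrable systems. KAM theory realizes most vectors in that regime. Far from it, MacKay and Meiss [14] found cantori of all incommensurate frequencies near the anti-integrable limit. Golé's ghost tori give a topological approach to the general case; see [11] for this and for a survey. The closest work to ours is by Levi [13]. He proved that in Hedlund-type metrics every rotation vector is represented by a geodesic, and noted that the general higher-dimensional statement is unknown.

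We show that it is false for Tonelli Hamiltonians, convex twist maps and Finsler metrics. The examples are $C^\infty$ and exist in the lowest possible dimension. They miss most vectors, in the sense of Lebesgue measure. Our perturbations depend on the momenta, so we do not settle the question within the smaller class of Riemannian metrics.

The construction starts from a pendulum with a very narrow peak. Near its separatrix an orbit alternates between a slow phase and a fast phase, and almost all intermediate mean velocities are carried by an exponentially thin layer. An exponentially small perturbation can therefore reorganize the whole layer. We use one to create new pendulums of the same kind, with the two phases exchanged and much longer. After infinitely many steps, the orbits that should realize the intermediate velocities have no mean velocity at all. Each step splits a separatrix, and the main difficulty is to keep the resulting chaotic orbits from realizing these velocities.

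The scheme is in the spirit of Anosov and Katok [1]. A related phenomenon for torus diffeomorphisms is Avila's counterexample to the Franks–Misiurewicz conjecture [3]. We use no results from these works.

Section 2 collects preliminaries. Section 3 states the results and introduces cells, the objects on which the induction runs. Section 4 gives an example of a cell. The inductive step is proved in section 5 and the theorems in sections 6–8. Two computations of a standard kind are placed in the appendices.

## 2. Preliminaries

### 2.1. Notations

Let $\mathbb T=\mathbb R/\mathbb Z$. A *Tonelli Hamiltonian* is a $C^\infty$ function $H(x,p,t)$ on $\mathbb T^n\times\mathbb R^n\times\mathbb T$ which is superlinear in $p$, has positive definite $H_{pp}$, and has a complete flow. A *rotation vector* of an orbit is a limit of $x(t)/t$ as $t\to+\infty$ or as $t\to-\infty$, where $x(t)$ is lifted to $\mathbb R^n$. We write $\mathcal R(H)$ for the set of rotation vectors of all orbits. Measure means outer Lebesgue measure. The letters $C,c$ denote positive absolute constants.

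Let $X=\mathbb T^2\times\mathbb R^2\times\mathbb T$. Displacements in the variables $(x,t)$ are vectors of $\mathbb R^3$, and $t(\cdot)$ is their last coordinate. Given a linear form $u$ on $\mathbb R^3$, the *slope* of a displacement is $u/t$, and the slope of a rotation vector $\omega$ is $u(\omega,1)$.

### 2.2. Tame functions

**Definition 1.** Let $\Lambda\ge2$. A smooth map is *$\Lambda$-tame* if, for every $j\ge0$, its derivatives of order $j$ are bounded by $\Lambda^{(j+1)^2}$. For angle-valued components we require this for $j\geq1$. An embedding is $\Lambda$-tame if it and its inverse are.

We use the following rules without comment.

* Sums, products, derivatives and compositions of $\Lambda$-tame maps are $\Lambda^C$-tame. So are $1/f$ if $|f|\ge1/\Lambda$, and $e^f$ if $e^f\le\Lambda$. So are inverse and implicit functions, if the inverse of the relevant Jacobian matrix is bounded by $\Lambda$.
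* If a $\Lambda$-tame vector field has first derivative bounded by $A$, then its flow up to time $T$ is $(\Lambda e^{(A+1)T})^C$-tame.

In each case the chain rule, or the variational equations, express a derivative of order $j\ge1$ as a sum of at most $(Cj)^{Cj}$ terms. Each term involves at most $Cj$ derivatives of the data, of total order at most $Cj$, and at most $Cj$ further factors bounded by $\Lambda$ or $e^{(A+1)T}$. This gives the rules. All cut-off functions below are rescalings of fixed Gevrey functions, so a cut-off at scale $1/\Lambda$ is $\Lambda^C$-tame.

### 2.3. Perturbations of two-forms

The orbits of a Hamiltonian $H$ on $X$ are the integral curves of the kernel of $\Omega_H=dp\wedge dx-dH\wedge dt$. We speak in the same way of the orbits of nearby closed two-forms. Moser's deformation argument [17] lets us perturb the form instead of the Hamiltonian.

**Lemma 2.** *Let $m\ge1$, and let $\beta$ be a smooth compactly supported one-form on $X$ with $\|\beta\|_{C^{m+1}}\le c_m$. For every smooth $H_0$ there are a smooth $H$ and a diffeomorphism of $X$ which takes the orbits of $H$ to those of $\Omega_{H_0}+d\beta$ and preserves rotation vectors. Outside $\operatorname{supp}\beta$ the diffeomorphism is the identity and $H=H_0$. Moreover*
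$$\|H-H_0\|_{C^m}\le C_m\big(1+\|H_0\|_{C^{m+1}(\operatorname{supp}\beta)}\big)\|\beta\|_{C^{m+1}}.$$

*Proof.* On $X\times\mathbb R\ni(z,p_t)$ the forms $\omega_s=dp\wedge dx+dp_t\wedge dt+s\,d\beta$, $0\le s\le1$, are symplectic. The field $\xi_s$ defined by $i_{\xi_s}\omega_s=-\beta$ is independent of $p_t$ and vanishes outside $\operatorname{supp}\beta$. Its time-one map has the form $(z,p_t)\mapsto(\Theta(z),p_t+f(z))$ and pulls $\omega_1$ back to $\omega_0$. Put $H=H_0\circ\Theta+f$. The map sends $\{p_t=-H\}$ to $\{p_t=-H_0\}$, where $\omega_1$ restricts to $\Omega_{H_0}+d\beta$. The lift of $\Theta$ is at bounded distance from the identity. The estimate follows from $\|\xi_s\|_{C^m}\le C_m\|\beta\|_{C^{m+1}}$. ∎

Let $\Sigma$ be a section transverse to the orbits, and $\Sigma\times[0,1]\ni(z,s)$ a flow box. If $G(z,s)$ has compact support in its interior, then adding $d(-G\,ds)$ to the form composes the transition through the box with the time-one map of the Hamiltonian $G$. We call this a *kick*. Vanishing near $s=0,1$ can always be arranged by reparametrizing time.

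## 3. Main results

### 3.1. Missing rotation vectors and directions

**Theorem 3.** *Let $n\ge2$, let $\mathcal B\subset\mathbb R^n$ be bounded, and let $\varepsilon>0$. There is a Tonelli Hamiltonian $H$ such that $\mathcal R(H)\cap\mathcal B$ has measure less than $\varepsilon$.*

**Theorem 4.** *Let $n\ge2$, $m\geq2$ and $\varepsilon>0$. There is a Tonelli Hamiltonian $H$ with $\|H-\frac12|p|^2\|_{C^m}<\varepsilon$ such that $\mathbb R^n\setminus\mathcal R(H)$ contains a compact set of positive measure.*

We prove both theorems in section 7. For small $\varepsilon$, the time-one maps in Theorem 4 are convex exact symplectic twist maps close to $(x,p)\mapsto(x+p,p)$.

The *asymptotic direction* of a geodesic ray on $\mathbb T^3$ is the limit of $x(t)/|x(t)|$ for its lift, when this limit exists.

**Theorem 5.** *For every $\varepsilon>0$ there is a $C^\infty$ strongly convex reversible Finsler metric on $\mathbb T^3$ for which the asymptotic directions of all geodesic rays form a subset of $S^2$ of measure less than $\varepsilon$.*

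We prove it in section 8.

**Remark 6.** By [10, 19] the dimensions cannot be lowered. The missing set must have empty interior, since rational vectors are realized. By KAM theory its relative measure in a fixed ball must be small for nearly integrable systems.

**Remark 7.** By Birkhoff's theorem, a missing vector is not the rotation vector of any ergodic invariant measure of compact support. So ergodicity cannot be added to Mather's existence theorem [16], even if minimality is dropped.

### 3.2. Cells

To a large number $N$ we attach the quantities
$$L=e^{N^{1/4}},\quad \sigma=e^{-N^{1/3}},\quad g=e^{-N^{1/2}},\quad R=\lfloor(\log\log N)^{1/6}\rfloor,\quad r=\lfloor R^{1/3}\rfloor,$$
$$\kappa=e^{-N/R^3},\quad w=e^{-N/R^2},\quad a_1=N/R,\quad a_2=NR,\quad E_i=e^{-a_i}.$$
We put $N'=1/\sigma$, and write $L',\sigma'$ for the quantities attached to $N'$. For large $N$, each term of the list
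$$N,\ L,\ \sigma^{-1},\ g^{-1},\ \kappa^{-1},\ w^{-1},\ E_1^{-1},\ E_2^{-1},\ \exp(L^C),\ L',\ \sigma'^{-1}$$
exceeds any fixed power of the preceding one. We always assume that $N$ is large, and $o(1)$ refers to $N\to\infty$.

**Definition 8.** A *zone* of size $N$ for a two-form $\Omega$ is a set $Z=\iota(U\times\mathbb T^2)\subset X$ with the following properties.

1. $I\subset[-L,L]$ is an open interval and $U\subset\mathbb T\times[-L,L]\times I$ is open. The embedding $\iota$ is $L$-tame. In coordinates $(\psi,P,J)\in U$ and $(\tau,y)\in\mathbb T^2$,
$$\iota^*\Omega=dP\wedge d\psi+dJ\wedge dy-dK\wedge d\tau ,$$
and $\tau$ increases along orbits. The function $K(\psi,P,J)$ is $L$-tame on the $1/L$-neighbourhood of $U$.
2. For $J\in I$, the function $K(\cdot,J)$ has a saddle $z_0(J)$, smooth in $J$, with value $K_0(J)$ and exponents $\pm\lambda(J)$. Put $E=K-K_0(J)$. The slice $U_J$ is the component of $\{|E|<\sigma\}$ containing $z_0$, and $|\nabla_zK|\ge|z-z_0|/L$ on it.
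3. In $U_J$, the level $E=0$ consists of the saddle and two homoclinic loops, labelled $\pm$. A level $E>0$ consists of two closed curves, one along each loop. A level $E<0$ is one closed curve along both loops. Over $|\psi-\frac12|\le\frac14$ the slice consists of two strips, one around each loop, and $\pm K_P\ge1/L$ on the strip $\pm$.

In a zone $E$ and $J$ are first integrals, and $dy/d\tau=K_J$. We write $a=-\log|E|$.

**Lemma 9.** *In a zone the loops have length at most $L^C$. Put $v=\lambda^{-1}(1,\partial_JK_0)$. There are $L^C$-tame functions $d_\pm(J)$ and $\rho_\pm(a,J)$ such that the increment $D$ of $(\tau,y)$ over one period of a closed level curve is*
$$D=\begin{cases}av+d_\pm+E^{1/2}\rho_\pm,&E>0,\\ 2av+d_++d_-+O(L^C|E|^{1/2}),&E<0.\end{cases}\tag{1}$$

The proof is in Appendix A.

Let $\ell:\mathbb R^2\to\mathbb R^3$ be the map that $\iota$ induces on the homology of the factor $\mathbb T^2$, and let $\gamma_\pm\in\mathbb Z^3$ be the classes of the loops. Put
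$$\mathbf v=\ell v,\qquad \mathbf d_\pm=\ell d_\pm+\gamma_\pm .$$
These are $L^C$-tame functions of $J$.

**Definition 10.** Let $u$ be a linear form of norm at most $L$. A zone is a *cell of accuracy $\eta$* for $(\Omega,u)$ if, for all $J\in I$:

1. $t(\mathbf v)\ge1/L$, $\ t(\mathbf d_-)\ge1/L$, and $N/2\le t(\mathbf d_+)/t(\mathbf v)\le2N$;
2. the slope of $\mathbf v$ is within $\eta$ of $0$, and the slope of $\mathbf d_+$ is within $\eta$ of $1$;
3. the slopes of $\mathbf d_-$ and $\mathbf d_++\mathbf d_-$ are at most $\eta$.

One turn along the loop $+$ produces a displacement close to $a\mathbf v+\mathbf d_+$. Its slope passes from nearly $1$ to nearly $0$ as $a$ runs from $a_1$ to $a_2$. So the intermediate slopes live in the layer $0<E<E_1$, which is much thinner than any power of $1/L$.

All three theorems follow from the next one.

**Theorem 11.** *Let $0<\eta<1/4$ and $m\in\mathbb N$, and let $N$ be large in terms of these. Let $Z$ be a cell of size $N$ and accuracy $\eta$ for $(\Omega_{H_0},u)$. There is a $C^\infty$ one-form $\beta$, compactly supported in $Z$, with $\|\beta\|_{C^m}\le2\exp(-N^{2/5})$ and the following property. The rotation vectors of orbits of $\Omega_{H_0}+d\beta$ in $Z$ with slope in $(2\eta,1-2\eta)$ form a set of measure at most $2/L$.*

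We prove it in section 6, by iterating the following lemma.

**Lemma 12.** *Let $Z$ be a cell of large size $N$ and accuracy $\eta\le1/2$ for $(\Omega,u)$. Put $\eta'=\eta+C/R$. There exist*

* *a one-form $\beta$, compactly supported in $Z$, with $\|\beta\|_{C^r}\le\exp(-N^{2/5})$,*
* *at most $L/w$ disjoint cells of size $N'$ and accuracy $\eta'$ for $(\Omega+d\beta,\,t-u)$, relatively compact in $Z$,*
* *a set $\mathcal E\subset\mathbb R^2$ of measure at most $L^{-2}$,*

*with the following property. If an orbit of $\Omega+d\beta$ lies in $Z$, outside the new cells, and has a rotation vector with slope in $(\eta',1-\eta')$, then this vector belongs to $\mathcal E$.*

## 4. An example of a cell

Fix an even Gevrey function $B$ which is supported in $[-1,1]$, is non-increasing on $[0,\infty)$, and equals $1-x^2/2$ for $|x|\le1/2$. Let $h_1,h_2$ be real analytic functions on $\mathbb R$ with positive second derivatives and $h_1(0)=h_1'(0)=0$. Let $I$ be a bounded open interval. We allow two cases: either $\mu>0$ is fixed, or $h_1(p)=p^2/2$ and $\mu$ is a fixed negative power of $N$.

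Let $p_-<0<p_+$ solve $h_1=\mu$, and put $c_\pm=|h_1'(p_\pm)|$. For $|x_1|\le1/2$ define
$$H_0=h_1(p_1)+h_2(p_2)+\mu B(x_1/\varsigma),\qquad \varsigma=\frac{\sqrt{\mu h_1''(0)}}{c_+N}.\tag{2}$$
Take $(\psi,P,J,\tau,y)=(x_1,p_1,p_2,t,x_2)$, $K=H_0$ and $u=x_1/c_+$. All bounds are polynomial in $N$, so $Z=\{|E|<\sigma,\ p_2\in I\}$ is a zone of size $N$, with $\lambda=c_+N$.

For $0<E\le\sigma$, a curve $\pm$ spends time $(1+o(1))/c_\pm$ in $|x_1|\ge\varsigma$ and time $(a+O(\log N))/\lambda$ in $|x_1|\le\varsigma$. Hence
$$t(\mathbf v)=\frac1{c_+N},\quad t(\mathbf d_\pm)=\frac{1+o(1)}{c_\pm},\quad u(\mathbf v)=0,\quad u(\mathbf d_\pm)=\pm\frac1{c_+}.$$
Thus $Z$ is a cell of accuracy $o(1)$.

Consider an orbit outside $Z$. If $p_2\notin I$, then $\omega_2\notin h_2'(I)$. If $p_2\in I$, $E\ge\sigma$ and $p_1>0$, then the period is at most its value $(1+o(1))/c_+$ at $E=\sigma$. In the remaining cases $\omega_1\le0$. So, for fixed $\eta$ and large $N$, no orbit outside $Z$ has its rotation vector in
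$$\mathcal Q=\big(2\eta c_+,(1-2\eta)c_+\big)\times h_2'(I).\tag{3}$$

## 5. Proof of Lemma 12

The constant in $\eta'$ may be increased finitely many times. Our estimates concern finite pieces of orbits, so they apply to both directions of time.

Let $\Sigma$ be the section $\psi=1/2$ in the strip $+$, with coordinates $(\tau,y,E,J)$. The *displacement of a return* to $\Sigma$ is $\ell(\Delta\tau,\Delta y)$ plus the classes of the loops followed. The true displacement between any two visits to $\Sigma$ differs by $O(L^C)$ from the sum over the intermediate returns.

### 5.1. An integrable perturbation

Let $\chi(E,J)$ be a $\sigma^{-C}$-tame cut-off, compactly supported in $(-\sigma,\sigma)\times I$, and equal to $1$ when $|E|\le\sigma/2$ and $\operatorname{dist}(J,\partial I)\ge\sigma$. Let $\vartheta_\pm$ be a form $f_\pm(\psi)\,d\psi$ on the strip $\pm$, supported in $1/4<\psi<1/3$, with integral $1$ along the loop. For $s=(s_0,s_+,s_-)\in[0,g]^3$ put
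$$\vartheta=s_0\,d\tau+s_+\vartheta_++s_-\vartheta_-,\qquad f=J\chi,\qquad\Omega_1=\Omega-d(f\vartheta).$$
Regarding $f$ as a function of $(K,J)$, we have
$$\iota^*\Omega_1=dP\wedge d\psi+dJ\wedge(dy-f_J\vartheta)-dK\wedge(d\tau+f_K\vartheta).$$
So $E,J$ remain first integrals, and $D$ changes by $O(\sigma a)$. Where $\chi=1$, the only change is that $\int\vartheta$ is added to $y$. There (1) still holds, after we add $(0,s_0/\lambda)$ to $v$, add $(0,s_0d_{\pm,1}+s_\pm)$ to $d_\pm$, and modify $\rho_\pm$. We keep the old names for these new vectors.

Throughout $Z$, displacements are given by the main terms of (1) up to $O(L^C\sigma^{1/2}a)$. Definition 10 therefore gives the following.

**(H)** A curve $+$ with $a\le2a_1$ has slope at least $1-\eta'$.

**(L)** A curve $+$ with $a\ge a_2$, a curve $-$, a curve with $E<0$, and an orbit tending to a saddle torus all have slope at most $\eta'$.

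### 5.2. Choice of resonances

Cover $\{J\in I:\operatorname{dist}(J,\partial I)\ge2\sigma\}$ by at most $L/w$ adjacent intervals of length $2w$, which we call *windows*. A window with centre $J_0$ is *good* if there are a primitive $q\in\mathbb Z^2$ with $|q|\le\kappa^{-C}$ and integers $m_\pm$ such that, at $J_0$,
$$|q\cdot v-\kappa|\le\kappa^2,\quad |q\cdot d_+-m_++\kappa a_1|\le\kappa^2,\quad |q\cdot d_--m_--2\kappa a_1|\le\kappa^2.\tag{4}$$

**Lemma 13.** *For some $s\in[0,g]^3$, the proportion of windows that are not good is at most $\sigma$.*

*Proof.* Fix $J_0$ and let $s$ range over $[0,1]^3$ in the formulas for $v,d_\pm$. We show that (4) can be solved outside a set of measure $C\kappa^2$. Since $C\kappa^2\le\sigma g^3$, the lemma then follows by averaging over the windows.

Write $v=\lambda^{-1}(1,\varrho)$, where $\varrho=\partial_JK_0+s_0$, and let $Q=\kappa^{-20}$. Outside a set of $s_0$ of measure $2/Q$ we have $\operatorname{dist}(k\varrho,\mathbb Z)\ge Q^{-2}$ for $1\le k\le Q$. Dirichlet's theorem then gives a primitive $n\in\mathbb Z^2$ with $1\le n_2\le Q$ and $Q^{-2}\le\lambda|n\cdot v|\le Q^{-1}$.

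Complete $n$ to a basis $(n,\tilde n)$ with $|\tilde n|\le|n|$. The vectors $q=\tilde n+in$ are primitive. They satisfy the first inequality in (4) for at least $\kappa^{-17}$ consecutive integers $i$, and for these $|q|\le\kappa^{-C}$.

As $s_\pm$ vary, $z=(n\cdot d_+,n\cdot d_-)$ is uniformly distributed in $\mathbb T^2$. So outside a set of measure $C\kappa^2$ we have $\operatorname{dist}(k\cdot z,\mathbb Z)\ge\kappa^2|k|^{-3}$ for all $k\in\mathbb Z^2\setminus\{0\}$. Any square of side $\kappa^2$ supports a function $F\ge0$ of mean $1$ with $\sum|k|^3|\hat F(k)|\le C\kappa^{-10}$. The sum of $F(iz)$ over our integers $i$ differs from their number by at most $C\kappa^{-12}$, so it is positive. Thus $iz$ visits every such square, which gives the other two inequalities. ∎

We fix this $s$ and work in one good window. Write $\lambda_0,\mathbf v,\mathbf d$ for the values of $\lambda,\mathbf v,\mathbf d_+$ at $J_0$, and put
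$$\theta=t(\mathbf v),\qquad \nu=t(\mathbf d)/\theta\in[N/3,3N].$$

On $\Sigma$ the momenta conjugate to $(\tau,y)$ are $\pi=(-K-s_0J,\,J)$, and $\nabla_\pi E=-\lambda v$. Complete $q$ to a basis $(q,\tilde q)$ of determinant $1$, with $|\tilde q|\le|q|$. Define canonical coordinates by
$$\varphi=q\cdot(\tau,y),\qquad \tilde y=\tilde q\cdot(\tau,y),\qquad \pi=\pi|_{E=0,\,J=J_0}+Pq+\tilde J\tilde q .$$
The old coordinate $P$ is not needed any more. Put
$$j=\frac{\tilde J}{w\lambda_0\,q\cdot v(J_0)}.$$
By Taylor's formula, $j-(J-J_0)/w$ is $w^{1/2}$ times an $L^C$-tame function of $E/w^4$ and $(J-J_0)/w$. Hence the set
$$\mathcal W=\{|E|<w^4,\ |j|<1-\sigma\}\subset\Sigma$$
lies over the window, and $(E,j)$ can replace the momenta as coordinates on it. At fixed $j$, the value of $J$ varies by at most $w^3$.

For $E>0$ put $b=a-a_1$. For functions of $(\varphi,a,j)$ we write $f_1\approx f_2$ if $(f_1-f_2)/\kappa$ is $\sigma^{-C}$-tame. From (1), (4) and $|q|w\le\kappa^3$ we obtain, on $\mathcal W$,
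$$\begin{aligned}\partial_PE&=-\lambda_0\kappa\alpha,&&\alpha\approx1,\\ q\cdot D-m_+&=\kappa\,(b+\kappa a\,h(a,j)),&&E>0,\\ q\cdot D-m_+-m_-&=\kappa\,(2a+a_1+O(\kappa^{1/2}a)),&&E<0,\end{aligned}\tag{5}$$
where $h$ is $L^C$-tame. We use the last two lines to lift the increments of $\varphi$ to $\mathbb R$.

The return map of $\Omega_1$ is symplectic and preserves the momenta. So on $\mathcal W\cap\{E>0\}$ it is the time-one map of a function $S(P,\tilde J)$ with $\partial_PS=q\cdot D-m_+$. By (5), at fixed $j$ we have $\partial_ES=-(b+\kappa ah)/(\lambda_0\alpha)$. Integration from $E=0$ gives
$$S=S_0(\tilde J)-\frac E{\lambda_0}F(a,j),\qquad F\approx b+1\quad\text{for }a\le2a_2.\tag{6}$$
The derivative $\partial_PS$ vanishes at a single value $a_c(j)\approx a_1$. Put
$$K_*(j)=S(a_2,j).$$

### 5.3. The kicks

Let $\chi_0$ be a cut-off supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\chi_1(j)$ be a cut-off supported in $|j|<1-\sigma$ and equal to $1$ for $|j|\le1-3\sigma$. Both take values in $[0,1]$. For $|\varphi|\le1/2$ define
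$$W=\nu^2\big(1-\chi_1(j)B(\varphi/\sigma)\big),\qquad \delta(j)=\frac{K_*(j)-S(a_c(j),j)}{1-e^{-\nu^2}},$$
$$G=\delta(j)\,\chi_0(E/w^4)\,\big(e^{-W}-e^{-\nu^2}\big).$$
The function $G$ is smooth and compactly supported in $\mathcal W$. By (6), $\lambda_0\delta/E_1\approx1$.

A kick by $G$ splits the old separatrix. Away from that separatrix, a much smaller second kick restores integrability. Put
$$\mathcal D_i=\{z\in\mathcal W:\ E>0,\ \ a<a_2+i,\ \ b<W+2\log N+i\}.$$
We write $\phi_f^s$ for the flow of a Hamiltonian $f$.

**Lemma 14.** *There are a function $K'=S_0+(E/\lambda_0)\,k(\varphi,a,j)$ on $\mathcal D_4$ and a time-dependent Hamiltonian $\tilde G$, independent of $\tilde y$ and compactly supported in $\mathcal D_4\cap\{|\varphi|<2\sigma\}$, such that:*

1. *$\phi_S^1\circ\phi_G^1\circ\phi_{\tilde G}^1=\phi^1_{K'}$ on $\mathcal D_2$.*
2. *$k=-(b+1)+e^{b-W}+\kappa\tilde k$ and $\tilde G=\kappa^{R^6}(E/\lambda_0)\tilde f$, where $\tilde k,\tilde f$ are $g^{-1}$-tame in $(\varphi,a,j)$ and time.*
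3. *$K'=S$ for $|\varphi|\ge2\sigma$ and near $E=w^4$.*
4. *For each $j$, the point $(\varphi,a)=(0,a_c(j))$ is critical for $K'$, and $K'=S+G$ there.*

The proof is in Appendix B.

In each good window we kick first by $\tilde G$ and then by $G$, in an $L^C$-tame flow box that starts at $\Sigma$. Let $\beta$ be the sum of $-f\vartheta$ and all these kicks. Passing from $(\varphi,a,j)$ to $(\tau,y,E,J)$ is $e^{CNR}$-tame on $\mathcal D_4$. So the three kinds of terms have $C^r$ norms at most
$$g\,\sigma^{-Cr^2},\qquad E_1w^{-Cr^2},\qquad \kappa^{R^6}e^{CNRr^2}.$$
Kicks in different windows have disjoint supports. Hence $\|\beta\|_{C^r}\le\exp(-N^{2/5})$.

The new return map preserves $\mathcal W$ and $j$. The kicks change $(\tau,y)$ by at most $w^4$, and change $E$ by at most $\kappa^{1/2}(E_1+|E|)$. Write $E^+,a^+,b^+$ for the values just after the kicks. A return with $E^+>0$ and $a^+\le2a_2$ has
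$$\Delta\varphi=\kappa\big(b^++O(\kappa^{1/2})\big),\qquad\text{displacement}=a^+\mathbf v+\mathbf d+O(\kappa).\tag{7}$$

### 5.4. The phase portrait of $K'$

Fix $j$. By Lemma 14 we have $k_a-k=b+O(\kappa^{1/2})$ in the $C^2$ norm, and
$$\partial_aK'=\frac E{\lambda_0}(k_a-k),\qquad \dot\varphi=\kappa\alpha(k_a-k),\qquad \dot a=-\kappa\alpha k_\varphi=O(\kappa^{1/2}).\tag{8}$$
So $K'$ decreases in $a$ for $b<b_c(\varphi)$ and increases for $b>b_c(\varphi)$, where $b_c=O(\kappa^{1/2})$. Its minimum over $a$ is
$$K_{\min}(\varphi)=S_0+\frac{E_1}{\lambda_0}\big(e^{-W}-1+O(\kappa^{1/2})\big),$$
again in the $C^2$ norm. We claim that
$$K_*-K_{\min}(\varphi)\ge c\,\frac{E_1}{\lambda_0}\min(1,\nu^2\varphi^2/\sigma^2).\tag{9}$$
If $e^{-W}<1/2$ at $\varphi=0$, this is clear, since $K_*-S_0=o(E_1/\lambda_0)$. Otherwise $\partial_\varphi^2e^{-W}\le-c\nu^2/\sigma^2$ for $|\varphi|\le\sigma/(2\nu)$, and outside this interval $e^{-W}$ is smaller than its maximum by at least $c$. By Lemma 14(4), $K_{\min}$ has a critical point at $0$ and $K_{\min}(0)\le K_*$. This proves (9). Note that $K_{\min}(0)=K_*$ when $|j|\le1-3\sigma$.

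For $b\ge-2$ we have $K'-K_{\min}\le C(E_1/\lambda_0)(b-b_c)^2$. Put $\Upsilon(\varphi)=\sigma'+\min(1,|\varphi|/\sigma)$. From (8) and (9),
$$|\dot\varphi|\ge c\kappa\Upsilon(\varphi)\quad\text{if }K'\ge K_*+\sigma'/2\text{ and }b\ge-2.\tag{10}$$
Since $\log(1/\sigma')=\sigma^{-1/3}$, we also have
$$\int_{-2\sigma}^{2\sigma}\frac{d\varphi}{\kappa\Upsilon}\le\frac{C\sigma^{2/3}}\kappa.\tag{11}$$

On the boundary of $\mathcal D_1$ where $a$ is largest, $K'>K_*+\sigma'$. Indeed, if $b=W+2\log N+1$, then $k\ge N^2-2NR>0$, so $K'>S_0>K_*+\sigma'$. If $a=a_2+1$, then $S_0-K'\le\frac12(S_0-K_*)$.

Therefore the part of $\{K'=K_*+\sigma'\}$ with $b>b_c$ is an invariant graph $a=a_\Gamma(\varphi,j)$ inside $\mathcal D_1$. It satisfies $a_\Gamma\ge a_2$ for $|\varphi|\ge2\sigma$, because $K'=S$ there. It divides $\mathcal W$ into two sets,
$$\mathcal A=\{E>0,\ a<a_\Gamma\},\qquad\mathcal C=\mathcal W\setminus\mathcal A .$$
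On $\mathcal A$ the return map equals $\phi^1_{K'}$ and is a bijection. Hence $\mathcal C$ is invariant as well.

For $|j|<1-3\sigma$, the point $(0,a_c)$ is a saddle of $K'$ with value $K_*$. By (8) and (9), the nearby levels are those of a pendulum. Let $U'$ be the union over these $j$ of the components of $\{|K'-K_*|<\sigma'\}$ through the saddle. The orbits through $U'\times\mathbb T\subset\mathcal A$ form the *new cell* of the window. Different windows give disjoint sets, relatively compact in $Z$.

### 5.5. Orbits outside the new cells

*Orbits through $\mathcal C$.* We show that their slopes are at most $\eta'$. An orbit that stops returning tends to a saddle torus, and (L) applies.

Consider a return from a point of $\mathcal C$. If $E>0$ and $b\le1$, the point moves by the flow of $K'$, with $\dot\varphi>0$ obeying (10). Otherwise $E^+\le E_1/2$, and (5) gives $\Delta\varphi\ge\kappa/2$. In both cases $\int d\varphi/(\kappa\Upsilon)$ increases by at least $c$. By (11), during one turn of $\varphi$ at most $C\sigma^{2/3}/\kappa$ returns start in $|\varphi|<2\sigma$.

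Every return has $\Delta\varphi\le C\kappa(a^++N)$, and the time component of its displacement is at least $c\theta(a^++N)$. So in time $T$ the angle $\varphi$ makes at most $C\kappa T/\theta+2$ turns.

Call a return *bad* if $E^+>0$ and $a^+<a_2$. The other returns have slope at most $\eta'$, by (L). A bad return starts in $|\varphi|<2\sigma$, since elsewhere there is no kick and $a_\Gamma\ge a_2$. It takes time at most $C\theta NR$ and has slope at most $2$. So bad returns occupy an asymptotic fraction at most $CNR\sigma^{2/3}<1/R$ of the time, which proves the claim.

*Orbits through $\mathcal A\setminus(U'\times\mathbb T)$ with $|j|<1-3\sigma$.* If $K'<K_*$, the orbit of $K'$ cannot cross $\varphi=0$. Otherwise $b<b_c$ and $\varphi$ decreases. In both cases the mean of $\Delta\varphi$ is at most $0$. By (7), long averages of $a^+$ are at most $a_1+1$. As in (H), the slope is at least $1-\eta'$.

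*The remaining orbits.* Those that avoid all the sets $\mathcal W$ are orbits of $\Omega_1$. In view of (H) and (L), we are left with orbits that always return with $E^+>0$ and belong to one of three classes:

1. $J$ is within $2\sigma$ of $\partial I$;
2. $E<w^4$, and $J$ lies in a window that is not good;
3. $E<w^4$, and $J$ is within $4\sigma w$ of an end of a window.

For each such orbit there is one value $J_*$ in the indicated range such that every return has displacement $a^+\mathbf v(J_*)+\mathbf d_+(J_*)+O(\epsilon a^+)$. Here $\epsilon=L^C\sigma^{1/2}$ in the first class and $\epsilon=L^Cw^2$ in the other two.

Let $\Pi(J,\xi)$ be the rotation vector $x/t$ of $(1-\xi)\mathbf v(J)+\xi\mathbf d_+(J)$, for $0\le\xi\le1$. This map is $L^C$-Lipschitz. The rotation vector of our orbit is within $L^C\epsilon$ of $\Pi(\{J_*\}\times[0,1])$. Hence an interval of values $J_*$ of length $l$ contributes a set of measure at most $L^C(l+\epsilon)$. Let $\mathcal E$ be the union of these sets. By Lemma 13 its measure is at most $L^C\sigma^{1/2}\le L^{-2}$.

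### 5.6. The new cells

It remains to check Definitions 8 and 10, with $(\varphi,P,\tilde J,\tilde y,K')$ in the roles of $(\psi,P,J,y,K)$.

Let $\Phi^s$ be the flow of $\Omega+d\beta$ with $\tau$ as time. Its return time $T(z)$ on $U'\times\mathbb T$ lies between $L^{-C}$ and $L^C$. Let $T_0=\frac12\inf T$. Let $\zeta$ be a fixed cut-off increasing from $0$ to $1$ on $[0,1]$ and constant near the ends. For $0\le\tau'\le1$ put
$$\iota'(z,\tau')=\Phi^{\,T_0\tau'+(T(\bar z)-T_0)\zeta(\tau')}(\bar z),\qquad\bar z=\phi_{K'}^{-\tau'}(z).$$
The return map is $\phi^1_{K'}$, so this defines an embedding of $U'\times\mathbb T^2$. The pull-back of $\Omega+d\beta$ equals the pull-back by $\bar z$ of the symplectic form of $\Sigma$, which is
$$dP\wedge d\varphi+d\tilde J\wedge d\tilde y-dK'\wedge d\tau'.$$
The generator of $\Phi$ is $e^{CNR}$-tame and has first derivative at most $L^C$. The function $K'$ and its flow up to time $1$ are $e^{CNR}$-tame, as one sees in the coordinates $(\varphi,a,j)$. So $\iota'$ is $\exp(L^C)$-tame, and hence $L'$-tame.

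For $|\varphi|\le\sigma/(2\nu)$ and $|b|\le1/2$, the function $(\lambda_0/E_1)K'$ has second derivatives $\partial_a^2\ge c$, $\partial_\varphi^2\le-c\nu^2/\sigma^2$ and $\partial_a\partial_\varphi=O(\kappa^{1/2})$. On the rest of $U'$ we have $|\partial_PK'|\ge c\kappa$, by (8) and (9). This gives the gradient bound in Definition 8.

Label by $+$ the loop on which $\varphi$ increases. By (6), at points of $U'$ with $|\varphi|\ge2\sigma$,
$$a=a_2+o(1)\ \text{ along the loop }+,\qquad b=-1+o(1)\ \text{ along the loop }-.\tag{12}$$
This gives the two strips, so the new cell is a zone of size $N'$. Linearizing (8) at the saddle, we find its exponent
$$\lambda'=(1+o(1))\,\kappa\nu/\sigma .$$

Take a level curve $\pm$ with $E'=K'-K_*>0$, period $T'$ and displacement $\mathbf D'$ per period. Returns to $\Sigma$ occur at unit intervals of $\tau'$. So the mean of $\Delta\varphi$ is $\pm1/T'$ and the mean displacement is $\mathbf D'/T'$. Averaging (7) gives
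$$\mathbf D'=T'\big(a_1\mathbf v+\mathbf d+O(\kappa^{1/3})\big)\pm\mathbf v/\kappa.\tag{13}$$

Apply Lemma 9 to the new zone. Letting $E'\to0$ in (13), we get
$$\lambda'\mathbf v'=a_1\mathbf v+\mathbf d+O(\kappa^{1/3}).$$
Now take $E'=\sigma'/2$. By (10)–(12), the period is $(1+o(1))/(\kappa NR)$ on the curve $+$ and $(1+o(1))/\kappa$ on the curve $-$. The term $\log(1/E')/\lambda'$ is at most $\sigma^{2/3}/\kappa$, and the remainder in (1) is $o(1)$. Therefore
$$\kappa\mathbf d'_+=\mathbf v+\frac{1+o(1)}{NR}(a_1\mathbf v+\mathbf d)+O(\kappa^{1/3}),$$
$$\kappa\mathbf d'_-=(1+o(1))(a_1\mathbf v+\mathbf d)-\mathbf v+O(\kappa^{1/3}),$$
where the factors $1+o(1)$ are scalars.

Recall that $t(\mathbf d)=\nu\theta$ and $a_1=N/R$. It follows that
$$t(\mathbf v')=(1+o(1))\frac{\sigma\theta}\kappa,\qquad t(\mathbf d_+')=(1+o(1))\frac\theta\kappa,\qquad t(\mathbf d_-')=(1+o(1))\frac{\nu\theta}\kappa .$$
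This is condition 1 of Definition 10, with $N'=1/\sigma$. The slopes of $\mathbf v'$, $\mathbf d'_-$ and $\mathbf d'_++\mathbf d'_-$ are within $C/R$ of the slope of $\mathbf d$. The slope of $\mathbf d'_+$ is within $C/R$ of the slope of $\mathbf v$. These are conditions 2 and 3 for the form $t-u$. ∎

## 6. Proof of Theorem 11

Let $Z$ be the only cell of generation $1$. Applying Lemma 12 to each cell of generation $k$, we obtain a form $\beta_k$ and the cells of generation $k+1$. The sizes satisfy $N_{k+1}=\exp(N_k^{1/3})$, so $R_{k+1}\ge2R_k$. For large $N$, all accuracies are therefore at most $3\eta/2$.

The cells of one generation are disjoint, so $\|\beta_k\|_{C^{r_k}}\le\exp(-N_k^{2/5})$, where $r_k\to\infty$. Thus $\beta=\sum\beta_k$ is smooth and satisfies the required bound. Every cell is invariant for the limit form, since the later perturbations are supported in compact invariant subsets of the cells of its generation.

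Suppose that an orbit lies in a cell of generation $k$ but in none of generation $k+1$. It is not affected by $\beta_{k+1},\beta_{k+2},\dots$, so Lemma 12 applies to it. By induction there are at most $L_k$ cells of generation $k$. So the rotation vectors of all such orbits with slope in $(2\eta,1-2\eta)$ form a set of measure at most $\sum L_k^{-1}\le2/L$.

It remains to show that an orbit lying in a cell of every generation has no such rotation vector. Suppose that it has one as $t\to+\infty$; the other case is symmetric. Take a generation of large index, and use the notation of section 5 for the window whose new cell contains the orbit. Let $s_*\in(2\eta,1-2\eta)$ be the slope of the rotation vector for the form, $u$ or $t-u$, used in this generation.

The later perturbations have size at most $2\exp(-N'^{2/5})$. By Gronwall's inequality they change one return to $\Sigma$ by at most $\exp(L^C)\exp(-N'^{2/5})\le\sigma'$. The orbit stays in the new cell, so all its returns lie in $U'\times\mathbb T$ and satisfy (7). By (8), $a$ changes by $o(1)$ in one return. The first return comes after a displacement $O(L^C)$.

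Let $n=\lfloor\sigma^{1/2}/\kappa\rfloor$. For $i=1,2,3$ let $\bar a_i$ be the mean of $a^+$ over the first $in$ returns. The elapsed times tend to infinity with the generation. So by (7) the slope of $\bar a_i\mathbf v+\mathbf d$ is $s_*+o(1)$. If $s_{\mathbf v}$ and $s_{\mathbf d}$ are the slopes of $\mathbf v$ and $\mathbf d$, this means that
$$\frac{\bar a_i}\nu=\frac{s_{\mathbf d}-s_*}{s_*-s_{\mathbf v}}+o(1),\qquad i=1,2,3.$$
The fraction lies between two positive constants that depend only on $\eta$. Hence on each of the first three blocks of $n$ returns, the mean of $a^+$ is comparable to $N$.

By (7), $\varphi$ advances in each block by an amount comparable to $N\sigma^{1/2}$, which is much larger than $\sigma$. Its total variation over the three blocks is at most $CNR\sigma^{1/2}=o(1)$.

By (12), once the orbit leaves the region $|\varphi|<2\sigma$, it keeps moving in the same direction. It cannot come back within the three blocks. So the returns lying in this region are consecutive. They cannot contain a whole block, and therefore they miss one of the three blocks entirely. On that block (12) shows that the mean of $a^+$ is either $NR+o(1)$ or at most $N/R$. Since $R\to\infty$, this is a contradiction. ∎

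## 7. Proof of Theorems 3 and 4

It is enough to treat $n=2$, since adding $\frac12\sum_{i>2}p_i^2$ to $H$ replaces $\mathcal R(H)$ by $\mathcal R(H)\times\mathbb R^{n-2}$.

Take $h_1(p)=h_2(p)=p^2/2$ in (2), and $\eta=1/8$. Then $c_+=\sqrt{2\mu}$ and $\varsigma=1/(\sqrt2N)$. Theorem 11 and Lemma 2 give a smooth $H$ which equals $H_0$ outside a compact subset of $Z$ and has $\|H-H_0\|_{C^m}\le1/L$, for any prescribed $m\geq2$ and large $N$. It is a Tonelli Hamiltonian. By section 4, the set $\mathcal R(H)\cap\mathcal Q$ has measure at most $2/L$, where $\mathcal Q$ is the rectangle (3).

For Theorem 3, fix $\mu$ and $I$ so large that $\mathcal B+k\subset\mathcal Q$ for some $k\in\mathbb Z^2$, and take $N$ large. The Hamiltonian $H(x+kt,p,t)-k\cdot p$ has the required property.

For Theorem 4, take $I=(-1,1)$ and $\mu=N^{-m-1}$. Then $\|H-\frac12|p|^2\|_{C^m}=O(1/N)$. The rectangle $\mathcal Q$ has measure $\sqrt{2\mu}$, which exceeds $2/L$ for large $N$. ∎

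## 8. Proof of Theorem 5

We first construct a Hamiltonian with bounded velocities. We then glue six copies of it, one for each face of a cube.

Fix a small rational $\eta>0$. Choose $h_1,h_2$ with second derivatives of the form $\mathrm{const}\cdot(1+(p-p_0)^2)^{-3/4}$, so that
$$h_1'(\mathbb R)=(-\eta,1),\qquad h_2'(\mathbb R)=(-1,1).$$
Choose $\mu$ with $c_+\ge1-\eta$, and $I$ with $h_2'(I)=(-1+\eta,1-\eta)$. In (2), multiply the potential by $\chi_0(p_1/A)\chi_0(p_2/A)$. Its Hessian in $p$ is $O(A^{-2})$, uniformly in $N$, while $h_i''$ is at least a constant times $A^{-3/2}$ on its support. We fix $A$ so large that $H_0$ is strongly convex in $p$, the cell $Z$ is unchanged, and the cut-off changes velocities by less than $\eta/2$.

An orbit with $p_2\notin I$ has $|\omega_2|\ge1-2\eta$. For large $A$, an orbit that reaches $|p_1|\ge A/2$ always has $|p_1|\ge A/4$, by conservation of energy. So it has $\omega_1\le\eta$ or $\omega_1\ge1-2\eta$. The other orbits are those of section 4.

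Now apply Theorem 11 and Lemma 2 with large $N$. We obtain a strongly convex $H$ with velocities in $[-2\eta,1+\eta]\times[-1-\eta,1+\eta]$, for which $\mathcal R(H)$ has measure $O(\eta)$.

Map this rectangle onto $[-1+\eta,1-\eta]^2$ by $\omega\mapsto M\omega+\omega_0$, with $M$ diagonal and $M,\omega_0$ rational. Replace $H$ by
$$H\big(kM^{-1}(x-\omega_0t),\,Mp,\,kt\big)+\omega_0\cdot p,$$
where the integer $k$ clears all denominators. The new Hamiltonian on $X$ has these properties:

* $H_{pp}>0$, $\ |\partial_{p_i}H|\le1-\eta$, and $\mathcal R(H)$ has measure $O(\eta)$;
* for some $A_1$ we have $H=h(p)$ when $|p|\ge A_1/2$, where $h$ is strongly convex on $\mathbb R^2$;
* $H$ is bounded below, and the set $\mathcal V=\nabla h(\{|p|\le A_1\})\subset(-1,1)^2$ has measure $4-O(\eta)$.

For $(x,p)\in T^*\mathbb T^3$ let $\hat x_i,\hat p_i$ be obtained by deleting the $i$-th coordinate, and put
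$$f_i(x,p)=p_i+H(\hat x_i,\hat p_i,x_i).$$
The six functions $\exp f_i(x,\pm p)$ have positive definite Hessians in $p$. Let $\mathcal M$ be their regularized maximum [9], obtained by convolving the function $\max$ in each variable with an even probability density supported in $[-1,1]$. It is smooth and even in $p$, and its Hessian in $p$ is positive definite. It does not depend on an argument that is more than $2$ below the largest one. It equals the largest one when all the others are that small.

For large $\Lambda$, the level $\mathcal S=\{\mathcal M=e^\Lambda\}$ is compact and surrounds the zero section. So it is the unit cosphere bundle of a smooth, strongly convex, reversible Finsler metric. The geodesics are the projections of its characteristics.

Suppose that $f_i(x,\pm p)=\Lambda+O(1)$ and $|\hat p_i|\le A_1$. Then $\pm p_i=\Lambda+O(1)$, and the other five exponents are at most $(1-\eta)\Lambda+O(1)$. It follows that $\mathcal S$ contains the six disjoint *caps*
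$$\{f_i(x,\pm p)=\Lambda,\ |\hat p_i|\le A_1\},$$
and that $\mathcal M$ is locally independent of $x$ at points of $\mathcal S$ outside the interiors of the caps. In particular the caps are invariant.

In a cap, the characteristics are the orbits of $H$ with $x_i$ as time, run forwards or backwards. Their asymptotic directions come from $\mathcal R(H)$, so they form a set of measure $O(\eta)$.

Outside the caps, geodesics are straight lines whose direction is the outer normal to the fibre of $\mathcal S$. The Gauss map of a fibre is injective. It sends each cap onto the cone over a copy of $\mathcal V$ in the corresponding face of the cube $[-1,1]^3$, because $\nabla_pH$ and $\nabla h$ are embeddings that agree on the circle $|p|=A_1$. So the directions of these lines lie outside the six cones, in a set of measure $O(\eta)$. Taking $\eta$ small finishes the proof. ∎

## Appendix A. Proof of Lemma 9

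The statement is local in $J$. The gradient bound gives $\lambda\ge1/L$. Taylor's formula with integral remainder and completion of squares give $L^C$-tame coordinates $(\xi_1,\xi_2)$ on a box $|\xi_i|\le r_0=L^{-C}$ around the saddle, in which $E=\xi_1\xi_2$.

The components of $D$ are the integrals over one period of $f=1$ and $f=K_J$. We split $f$ by a cut-off which is supported in the box and equals $1$ on the half-size box.

Outside the smaller box $|\nabla K|\ge L^{-C}$. There we cover $U_J$ by $L^C$ discs, in each of which the level curves are tame graphs. This bounds the length of the loops. It also shows that the outer contribution along each loop is an $L^C$-tame function of $(E,J)$, across $E=0$. So it equals its value at $E=0$ plus $E$ times a tame function.

After reflections, a passage through one quadrant of the box contributes
$$\int_{|E|/r_0}^{r_0}F(\xi,|E|/\xi)\,\frac{d\xi}\xi,$$
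where $F$ is $L^C$-tame and $F(0,0)=f(z_0)/\lambda$. Write
$$F=F(0,0)+\xi_1F_1(\xi_1)+\xi_2F_2(\xi_2)+\xi_1\xi_2F_3(\xi_1,\xi_2).$$
The contribution becomes
$$F(0,0)\,a+\sum_{i=1,2}\Big(F(0,0)\log r_0+\int_0^{r_0}F_i\Big)-\int_0^{|E|/r_0}(F_1+F_2)+|E|\int_{-\log r_0}^{a+\log r_0}F_3(e^{-s},e^{s-a})\,ds .$$
The last two terms are $|E|^{1/2}$ times an $L^C$-tame function of $(a,J)$. Each summand in the middle is attached to one half-axis.

A curve with $E>0$ passes through one quadrant, bounded by the two ends of its loop. A curve with $E<0$ passes through two quadrants, bounded by all four half-axes. This gives (1). ∎

## Appendix B. Proof of Lemma 14

We use the averaging procedure of [18, 6], with norms weighted by $E$. Write $[f]=(E/\lambda_0)f$ for a function $f$ of $(\varphi,a,j)$ and time. By (5), the Hamiltonian $[f]$ preserves $j$ and gives
$$\dot\varphi=\kappa\alpha(f_a-f),\qquad\dot a=-\kappa\alpha f_\varphi .$$
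Let $f_1,f_2$ be $\Lambda$-tame, with $\sigma^{-1}\le\Lambda\le g^{-1}$. Then for $|\xi|\le1$ and $i\geq0$,
$$[f_1]\circ\phi^\xi_{\kappa^i[f_2]}-[f_1]=\kappa^{i+1}[f_3],\qquad f_3\ \text{is }\Lambda^C\text{-tame}.\tag{14}$$
Each such flow moves $(\varphi,a)$ by less than $\kappa^{1/2}$. We use $O(R^6)$ of them. So if we start on $\mathcal D_6$, everything below is defined on $\mathcal D_5$.

Let $\zeta$ be as in section 5.6. The map $\phi_S^1\circ\phi_G^1$ is the time-one map of the $1$-periodic Hamiltonian
$$\mathcal H_0=S+\dot\zeta(s)\,G\circ\phi_S^{-s}=S_0+[k_0]+[f_0(s)].$$
Here $k_0=-F$, and $f_0\approx\dot\zeta(s)e^{b-W}$. To see this, note that $e^{b-W}\le CN^2$ on $\mathcal D_6$, that $e^{b-\nu^2}\le\kappa$ there, and that $e^b\le\kappa$ wherever $\chi_0\ne1$.

Suppose we have $\mathcal H_i=S_0+[k_i]+\kappa^i[f_i(s)]$. Let $\bar f_i$ be the mean of $f_i$ in $s$, and put
$$Y_s=\kappa^i\Big[\int_0^s(f_i-\bar f_i)\Big].$$
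The change of variables $\phi^1_{Y_s}$ is $1$-periodic in $s$ and is the identity at $s=0$. So it preserves the time-one map. It transforms $\mathcal H_i$ into
$$\mathcal H_{i+1}=\mathcal H_i\circ\phi_{Y_s}^1-\int_0^1\partial_sY_s\circ\phi^\xi_{Y_s}\,d\xi .$$
By (14) this has the same form, with $k_{i+1}=k_i+\kappa^i\bar f_i$.

We make $M=R^6\le\log\log N$ steps. The final tameness constant is at most $\sigma^{-C^M}\le g^{-1}$. Put $K'=S_0+[k_M]$. This gives the formula for $k$ in property 2.

Each step changes nothing outside the closure of $\bigcup_s\operatorname{supp}f_i(s)$. So these sets do not grow, which gives property 3.

At $z_c=(0,a_c)$ the differentials in $(\varphi,P)$ of $[k_0]$ and of all $[f_0(s)]$ vanish. Inductively, $z_c$ is fixed by the flow of $Y_s$ and is critical for $\mathcal H_{i+1}$, and $\mathcal H_{i+1}(z_c,s)$ is the mean of $\mathcal H_i(z_c,\cdot)$. This gives property 4.

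Finally, $\phi_S^1\circ\phi_G^1=\phi_{K'}^1\circ\phi_Q^1$, where $Q_s=\kappa^M[f_M(s)]\circ\phi^s_{K'}$. The inverse of $\phi_Q^1$ is the time-one map of $-Q_{1-s}$. Let $\tilde G$ be $-Q_{1-s}$ times a $\sigma^{-C}$-tame cut-off which equals $1$ on $\mathcal D_3$ and vanishes outside $\mathcal D_{7/2}$. This gives property 1 and the rest of property 2. All identities are between Hamiltonians on the four-dimensional section, so they include the variable $\tilde y$. ∎
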